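\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\rr{\mathbb{R}}\def\hh{\mathbb{H}}\def\ee{\mathbb{E}}\def\pp{\mathbb{P}}
\def\i{\mathrm{i}}\def\d{\mathrm{d}}\def\e{\mathrm{e}}\def\eps{\varepsilon}
\def\mb{\mathfrak{m}}\def\1{\mathbf{1}}\def\GG{\mathsf{G}}
\def\V{\mathcal{V}}\def\B{\mathcal{B}}\def\N{\mathcal{N}}\def\W{\mathcal{W}}
\def\D{\mathcal{D}}\def\M{\mathcal{M}}\def\E{\mathcal{E}}
\def\dK{d_{\mathrm{K}}}\def\HS{\mathrm{HS}}\def\med{\lambda_{\mathrm{med}}}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\tr{\operatorname{tr}}\def\diag{\operatorname{diag}}\def\osc{\operatorname{osc}}

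\title{The distribution of a single eigenvalue of a general Wigner-type matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the law of a single eigenvalue of a real symmetric matrix of general Wigner-type on the scale of the eigenvalue spacing. To each energy we attach an explicit effective dimension $K$. Up to an explicit bounded shift, the eigenvalue at that energy is distributed like the median eigenvalue of a GOE matrix of size $K$, with an error $O(K^{-c})$ in Kolmogorov distance. The estimate is uniform in the size of the matrix and assumes nothing about the density of states or the solution of the quadratic vector equation. It allows $4+\nu$ moments and an arbitrary diagonal expectation. We deduce the optimal rate in the central limit theorem of Landon, Lopatto and Sosoe, extend that theorem up to edges and cusps, and show that the eigenvalue counting function is asymptotically normal if and only if $K\to\infty$.
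\end{abstract}

\tableofcontents

\section{Introduction}

The eigenvalues of a large random matrix stay very close to the quantiles $\gamma_i$ of a deterministic density $\rho$. Gustavsson \cite{gust} found the law of the deviation for the GUE. In units of the spacing, a bulk eigenvalue is asymptotically Gaussian with variance proportional to $\log N$. O'Rourke \cite{orourke} obtained the GOE analogue, and the result is now known for all Wigner matrices \cite{TV,LS,BM}.

Matrices of general Wigner-type \cite{AEK} have independent entries whose variances are comparable but otherwise unrestricted. Their density is described by a quadratic vector equation and can have several bands, cusps and small local minima. Landon, Lopatto and Sosoe \cite[Theorem 2.2]{LLS} extended Gustavsson's theorem to this class under two further hypotheses:
\begin{itemize}
\item[(A)] the solution of the quadratic vector equation is uniformly bounded;
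\item[(B)] $\rho$ is supported on one interval, is bounded below inside it, and vanishes like a square root at its ends.
\end{itemize}
For $cN\le i\le(1-c)N$, they showed that smooth functions of $N\rho(\gamma_i)(\lambda_i-\gamma_i)/\sqrt{\log N}$ have the same expectation as for the GOE, up to $O((\log N)^{-1/10})$.

Division by $\sqrt{\log N}$ erases all dependence on the model, and the resulting convergence is very slow. Here we describe $N\rho(\gamma_i)(\lambda_i-\gamma_i)$ itself. Its law depends on the matrix and on the index through only two numbers, a shift $b$ and an effective dimension $K$. Theorem \ref{thm:main} states that
\[
N\rho(\gamma_i)(\lambda_i-\gamma_i)\ \approx\ b-\tfrac12+\big(\text{median eigenvalue of a $K\times K$ GOE, in units of its spacing}\big),
\]
with an error $O(K^{-c})$. Neither (A) nor (B) is assumed, and the index is unrestricted. In the bulk $K\asymp N$. Under (A), $K$ is at least a constant times the number of quantiles between $\gamma_i$ and the nearest edge or local minimum of $\rho$. Since $N$ does not enter the error, $K$ may diverge arbitrarily slowly.

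\subsection{Proof strategy}

We keep the outline of \cite{LLS}: a central limit theorem on large scales, Dyson Brownian motion (DBM), homogenization, and a moment comparison. The local laws and the homogenization theorem used there lose powers of $N$ and require regularity of $\rho$. We therefore prove replacements whose errors depend only on $K$.

We first split off a GOE component of relative size $t=K^{-\delta}$. The remaining matrix has to be studied only near one spectral parameter, at which its stability operator has an inverse of size $O(1/t)$. Crude estimates suffice there, and they give the exact mean and variance of the log-determinant. The effects of edges and cusps are all carried by the GOE component. They enter through the derivative of a single analytic function $\zeta$, and an exact factorization of determinants shows that $t$ cancels from the answer.

We next follow the log-determinant along the characteristics of DBM. This shows that local averages of the particle positions equal a random constant plus a universal Gaussian field. To pass from averages to one particle, we use orthogonal invariance. It implies that the law of an eigenvalue of a diagonal matrix plus a GOE depends essentially only on local averages of the diagonal (Lemma \ref{lem:avg}). This short argument takes the place of parabolic regularity theory.

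Finally, we apply Lindeberg's method to an observable that contains a smooth cutoff on the resolvent entries. Its derivatives are bounded deterministically. Hence no local law is needed for the original matrix, and $4+\nu$ moments are enough.

\subsection{Relation to prior work}

The closest result is \cite{LLS}. Theorem 2.3 of that paper computes the mean of a bulk eigenvalue under (A) and (B), and our shift agrees with that formula. For generalized Wigner matrices, whose density is semicircular, Bourgade \cite{bourgade} and Mody \cite{mody} proved joint Gaussian limits that include indices near the edge. Riabov \cite{R1,R2} proved central limit theorems for smooth mesoscopic statistics of Wigner-type matrices under (A), in the bulk and at all singularities. Erd\H{o}s and Lee \cite{EL} treated such statistics for correlated matrices in the bulk. These last results do not apply to indicator functions. Gaussian tail bounds for Wigner eigenvalues are in \cite{BLZ}, fluctuations for $\beta$-ensembles in \cite{BMP}, and local laws for arbitrarily deformed Wigner matrices in \cite{CEH}. Asymptotics of counting statistics that include the constant term are known for invariant ensembles; see \cite{IK,CMNN}.

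The method of characteristics for DBM is taken from \cite{HL}; see \cite{vSW} for resolvent entries and \cite[Section 7]{LS2} for the log-determinant. That a single particle is governed by a mesoscopic linear statistic is the conclusion of the homogenization theory of \cite{BEYY,LSY,bourgade}. Our proof of it is different, and starts from a classical identity for Hessians of spectral functions \cite{LewS}. Section \ref{sec:clt} uses interpolation and cumulant expansions as in \cite{LP}, and a two-resolvent equation of the kind found in \cite{EKYY,LLS}. The moment comparison goes back to \cite{TV}.

\subsection{Organization of the paper}

Section \ref{sec:main} contains the results and Section \ref{sec:inputs} the two main technical inputs. Section \ref{sec:qve} is deterministic. The first input is proved in Section \ref{sec:clt}, and the second in Sections \ref{sec:dbm} and \ref{sec:homog}. They are combined in Section \ref{sec:gde}. The main theorem is proved in Section \ref{sec:removal} and its consequences in Section \ref{sec:cor}.

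\section{Model and main results}\label{sec:main}

\begin{defn}\label{def:W}
A real symmetric $N\times N$ matrix $W$ is of general Wigner-type if its entries on and above the diagonal are independent, $\ee W=\diag(a)$ for some $a\in\rr^N$, and the variances $S_{jl}=\operatorname{Var}W_{jl}$ and the moments satisfy
\[
s_*\le NS_{jl}\le s^*,\qquad \ee\big|\sqrt N(W_{jl}-\ee W_{jl})\big|^{4+\nu}\le\mu_* .
\]
Here $s_*,s^*,\mu_*>0$ and $\nu\in(0,1]$ are the model parameters. No bound on $a$ is assumed.
\end{defn}

Let $\kappa_{jl}$ be the fourth cumulant of $W_{jl}$, and let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues. For $z$ in the upper half-plane $\hh$, the quadratic vector equation
\begin{equation}\label{qve}
-1/\mb_j(z)=z-a_j+(S\mb(z))_j
\end{equation}
has a unique solution in $\hh^N$. Each $\mb_j$ is the Stieltjes transform of a compactly supported probability measure \cite[Theorem 2.1]{QVE}. The average of these measures has a continuous density $\rho$ (see Section \ref{sec:qve}). We identify vectors with diagonal matrices and set
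\begin{align*}
\V[S,\kappa,\mb]&=\log\frac{|\det(1-S\mb^2)|}{\det(1-S|\mb|^2)}-\sum_jS_{jj}(\Im\mb_j)^2+\frac12\sum_{j,l}\kappa_{jl}\big(\Im[\mb_j\mb_l]\big)^2,\\
\B[S,\kappa,\mb]&=\frac12\Im\Big[\log\det(1-S\mb^2)+\tr S\mb^2-\frac12\sum_{j,l}\kappa_{jl}\mb_j^2\mb_l^2\Big].
\end{align*}
For $z\in\hh$ the spectral radius of $S|\mb|^2$ is less than one, and $\log\det$ is defined by its power series. If $\rho(E)>0$, the \emph{effective dimension} and the \emph{shift} at $E$ are
\begin{equation}\label{Kdef}
K(E)=\frac\pi2N\rho(E)\lim_{\eta\downarrow0}\eta\,\e^{\V[S,\kappa,\mb(E+\i\eta)]},\qquad
b(E)=\frac1\pi\lim_{\eta\downarrow0}\B[S,\kappa,\mb(E+\i\eta)].
\end{equation}
Both limits exist by Lemma \ref{lem:fact}. If $\rho(E)=0$ we put $K(E)=0$.

For odd $n$, take an $n\times n$ GOE matrix with off-diagonal variance $1/n$, and let $X_n$ be $n/\pi$ times its median eigenvalue. We write $\dK(X,Y)=\sup_x|\pp(X\le x)-\pp(Y\le x)|$. Throughout, $Z$ is a standard Gaussian independent of all other variables.

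\begin{thm}\label{thm:main}
There are $c,C>0$, depending only on the model parameters, such that the following holds for every $N$ and every $W$ of general Wigner-type. Suppose that $K=K(E)\ge2$, and let $n$ be the smallest odd integer with $n\ge K$. Put $\iota=N\int_{-\infty}^E\rho$, let $i$ be an index with $|i-\iota|\le\log K$, and put $d=i-\iota-\frac12$. Then
\begin{equation}\label{main}
\dK\Big(N\rho(E)(\lambda_i-E),\ X_n+b(E)+d\Big)\le CK^{-c}.
\end{equation}
\end{thm}

For the quantile $E=\gamma_i$ we have $\iota=i$ and $d=-\frac12$. The next statement locates the energies at which $K$ is large.

\begin{prop}\label{prop:K}
Let $\rho(E)>0$.
\begin{itemize}
\item[(i)] We have $|b(E)|\le C$ and
\[
K(E)\asymp\frac{N\rho(E)^2}{1+|N^{-1}\sum_j\mb_j'(E)|},\qquad K(E)\gtrsim\sum_j\Big(\frac{\Im\mb_j(E)}{|\mb_j(E)|}\Big)^4\gtrsim N\rho(E)^4 .
\]
In particular $K(E)\asymp N$ whenever $\rho(E)\ge c$.
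\item[(ii)] If $a=0$ and \textup{(A)} holds, then $K(E)\ge c\inf_\tau N|\int_\tau^E\rho|$. Here $\tau$ runs over the spectral edges and the local minima of $\rho$ in its support, and $c$ also depends on the bound in \textup{(A)}.
\end{itemize}
\end{prop}

\begin{cor}\label{cor:rate}
There is an absolute constant $v_*\in\rr$ such that, in the setting of Theorem \ref{thm:main} and for $K\ge C$,
\[
\dK\Big(N\rho(E)(\lambda_i-E),\ b(E)+d+\sqrt{\pi^{-2}\log K+v_*}\;Z\Big)\le\frac C{(\log K)^2}.
\]
\end{cor}

\noindent{\bf Remark.} If $\rho(\gamma_i)\ge c$ and $F$ is a Schwartz function, the corollary gives
\[
\ee F\Big(\frac{N\rho(\gamma_i)(\lambda_i-\gamma_i)}{\sqrt{\log N}}\Big)=\ee F(Z/\pi)+\frac{b(\gamma_i)-\frac12}{\sqrt{\log N}}\,\ee F'(Z/\pi)+O\Big(\frac1{\log N}\Big).
\]
So the exponent $1/10$ in \cite[Theorem 2.2]{LLS} can be replaced by $1/2$. It cannot be raised further, because changing $\kappa$ changes $b$ and leaves $\rho$ fixed.

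\medskip
Divergence of $K$ is the exact condition for a central limit theorem for $\N(E)=\#\{j:\lambda_j\le E\}$.

\begin{thm}\label{thm:iff}
If $K=K(E)\ge2$, then $\dK\big(\pi(\N(E)-\iota)/\sqrt{\log K},Z\big)\le C(\log K)^{-1/2}$. If $K(E)\le A$, then $\max_j\pp(\N(E)=j)\ge c_A>0$. Hence, along any sequence of matrices and energies with fixed model parameters, some affine normalization of $\N(E)$ converges to $Z$ if and only if $K(E)\to\infty$.
\end{thm}

\noindent{\bf Remark.} We do not find the best exponent $c$ in \eqref{main}, and we treat only real matrices and one eigenvalue at a time. For bounded $K$ the estimate \eqref{main} is empty. Other laws appear in that regime, for instance the Tracy--Widom law at a regular edge \cite{AEKS}.

\subsection{Notation and normalization}

We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Constants may depend on the model parameters and on fixed exponents such as $\eps$ and $p$, but never on $N$ or $a$. In proving upper bounds we may assume that the large parameters $K,k,n$ exceed any fixed constant. For a random variable, $\|\cdot\|_p$ is the $L^p$ norm. The letter $\GG$ denotes a GOE matrix with off-diagonal variance $1$ and diagonal variance $2$, and $\med$ denotes the median eigenvalue.

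From now on we work with $H=\sqrt NW$, and $S,\kappa,a,\mb,E$ refer to $H$. Thus $s_*\le S_{jl}\le s^*$. We put $m=\sum_j\mb_j$ and $\varrho=\Im m/\pi$, a density of mass $N$. The functionals $\V$ and $\B$ are scale invariant. In \eqref{Kdef} and \eqref{main}, $N\rho(E)$ is simply replaced by $\varrho(E)$.

\subsection{Free convolution}\label{sec:fc}

We use the following results of Biane \cite{biane}. Let $\varrho_0$ be a compactly supported measure of mass $N$, with Stieltjes transform $m_0$. For $s>0$ put $z_s(w)=w-sm_0(w)$. This map is a conformal bijection from $\{w\in\hh:\Im z_s(w)>0\}$ onto $\hh$. Its inverse $\omega_s$ extends continuously to $\rr$, and $\omega_s(z_s(w))=w$ for all $w\in\hh$ with $\Im z_s(w)\ge0$. The function $m_s=m_0\circ\omega_s$ is the Stieltjes transform of a continuous density $\varrho_s$ of mass $N$. It satisfies $\omega_s(z)=z+sm_s(z)$ and $\partial_sm_s=m_sm_s'$.

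\section{Main technical inputs}\label{sec:inputs}

The first input, proved in Section \ref{sec:clt}, concerns spectral parameters far from the real axis.

\begin{prop}\label{prop:global}
Let $H^0$ be symmetric with independent centered entries bounded by a constant, with variances $S^0$ and fourth cumulants $\kappa^0$. Let $\mb^0$ solve \eqref{qve} for $(S^0,a)$, and let $m_0=\sum_j\mb^0_j$ be the Stieltjes transform of $\varrho_0$. Fix $w\in\hh$ and put
\[
\eta=\Im w,\qquad\mb=\mb^0(w),\qquad\theta=2+\Im m_0(w)/\eta,\qquad G=(H^0+a-w)^{-1}.
\]
There is an absolute constant $C_1$ such that the following holds for each $p\ge2$ and $\eta\ge C_p\theta^{C_1}$.
\begin{itemize}
\item[(a)] $\|\tr G-m_0(w)\|_p\lesssim\theta^{C_1}/\eta$ and $\|G_{jl}-\delta_{jl}\mb_j\|_p\lesssim\theta^{C_1}|\mb_j\mb_l|$.
\item[(b)] Let $U_0(w)=\Im[\tr\log(H^0+a-w)-\int\log(x-w)\varrho_0(\d x)]$, and let $\V^0,\B^0$ be the values of $\V,\B$ at $(S^0,\kappa^0,\mb)$. Then $\V^0\ge0$ and, for $\xi\in\rr$,
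\[
\big|\ee\,\e^{\i\xi U_0(w)}-\e^{\i\xi\B^0-\xi^2\V^0/2}\big|\lesssim|\xi|(1+|\xi|)^4\theta^{C_1}/\eta .
\]
\end{itemize}
\end{prop}

The second input concerns DBM, scaled so that the final density at $E$ is one. Let $\varrho_0$ be as in Section \ref{sec:fc}, and suppose that $\varrho_T(E)=1$. Put
\[
\zeta=z_T,\qquad w_0=\omega_T(E),\qquad k=\tfrac12\pi^2T|\zeta'(w_0)|,\qquad\iota=\int_{-\infty}^E\varrho_T .
\]
Thus $\Im w_0=\pi T$ and $\Im m_0(w_0)=\pi$. Let $H_0$ be a deterministic symmetric $N\times N$ matrix. Let $H_s=H_0+\mathsf B_s$, where $\mathsf B_s$ is a symmetric matrix Brownian motion distributed as $\sqrt s\,\GG$ at time $s$. Denote the eigenvalues of $H_s$ by $x_1(s)\le\dots\le x_N(s)$, and set
\[
g_s(z)=\tr(H_s-z)^{-1},\qquad\Delta_s=g_s-m_s,\qquad U_s(z)=\Im\Big[\tr\log(H_s-z)-\int\log(x-z)\varrho_s(\d x)\Big].
\]
Fix $0<\eps\le10^{-6}$. We call $H_0$ and an integer $i$ \emph{admissible} if
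\begin{equation}\label{adm}
\sup_{|w-w_0|\le\pi T/2}|\Delta_0(w)|\le k^{1/10}/T,\qquad|U_0(w_0)|\le k^\eps,\qquad|i-\iota|\le k^\eps .
\end{equation}

\begin{prop}\label{prop:dbm}
For each large $n$ there is a random variable $Y_n$, whose law depends only on $n$, with the following property. If $n^{1/2}\le k\le n^2$ and \eqref{adm} holds, then, with $d=i-\iota-\frac12$,
\[
\dK\Big(x_i(T)-E,\ Y_n+d+\frac{U_0(w_0)}\pi+\frac{\arg\zeta'(w_0)}{2\pi}+\frac1\pi\sqrt{\log(k/n^{1/10})}\,Z\Big)\le Cn^{-c}.
\]
The constants depend only on $\eps$.
\end{prop}

\section{Estimates on the quadratic vector equation}\label{sec:qve}

We begin with a distortion estimate that holds for every measure $\varrho_0$.

\begin{lem}\label{lem:taylor}
Let $\zeta(w)=w-tm_0(w)$ with $t>0$. Suppose that $y=\Im w_0>0$ and $\Im\zeta(w_0)\ge0$. Then $|\zeta'(w_0)|\le2$ and
\begin{equation}\label{Rezeta}
\Re\zeta'(w_0)\ge2t\int\Big(\Im\frac1{x-w_0}\Big)^2\varrho_0(\d x)>0 .
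\end{equation}
If $\Im w\ge y/4$ and $D=|w-w_0|/y$, then
\begin{equation}\label{taylor}
|\zeta(w)-\zeta(w_0)|\lesssim y|\zeta'(w_0)|(D+D^4).
\end{equation}
Consequently $|\zeta''|\lesssim|\zeta'(w_0)|/y$ on $\{D\le\frac12\}$. For small $c_0$ we have $|\zeta'/\zeta'(w_0)-1|\le\frac12$ on $\{D\le c_0\}$, and the image of this disc contains the disc of radius $c_0y|\zeta'(w_0)|/2$ about $\zeta(w_0)$.
\end{lem}

\begin{proof}
Put $\phi=(x-w_0)^{-1}$, so that $\Im\phi=y|\phi|^2$, and integrate against $\varrho_0$. The number $\alpha=\Im\zeta(w_0)/y=1-t\int|\phi|^2$ is nonnegative, and
\[
\zeta'(w_0)=1-t\int\phi^2=\alpha-2\i t\int\phi\Im\phi,\qquad\Re\zeta'(w_0)=\alpha+2t\int(\Im\phi)^2 .
\]
This gives the first two claims and $ty^2\int|\phi|^4\le|\zeta'(w_0)|$. Since $|y\phi^3-\phi\Im\phi|=2(\Im\phi)^2$, it also gives $ty|\int\phi^3|\le2|\zeta'(w_0)|$. Now insert into $m_0(w)$ the identity
\[
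\frac1{x-w}=\phi+(w-w_0)\phi^2+(w-w_0)^2\phi^3+\frac{(w-w_0)^3\phi^3}{x-w},
\]
and use $|x-w|^{-1}\le(1+4D)|\phi|$. This proves \eqref{taylor}. The rest follows from Cauchy's estimate and Rouch\'e's theorem.
\end{proof}

For $0<t\le s_*/2$ put $S^0=S-t\1\1^T$, where $\1$ is the vector of ones. Define $\mb^0,m_0,\varrho_0$ from $(S^0,a)$, and let $\zeta=z_t$ and $\omega=\omega_t$. Uniqueness in \eqref{qve} gives $\mb(z)=\mb^0(z+tm(z))$, and hence $\varrho=\varrho_t$ and $\mb=\mb^0\circ\omega$. In particular $\varrho$ is continuous. By \eqref{Rezeta}, $\mb$ extends analytically across every $E$ with $\varrho(E)>0$. For such $E$ put
\begin{equation}\label{qk}
q=\pi\varrho(E),\qquad w_0=\omega(E),\qquad k=\tfrac12tq^2|\zeta'(w_0)|,
\end{equation}
so that $\Im w_0=tq$.

\begin{lem}\label{lem:fact}
If $|w-w_0|\le\frac34tq$ and $\mb=\mb^0(w)$, then $\Im m_0(w)\asymp q$ and
\begin{equation}\label{msize}
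\Im\mb_j\asymp q|\mb_j|^2,\qquad\sum_j|\mb_j|^2\asymp1,\qquad|\mb_j|\lesssim\frac1q,\qquad\sum_j\Big(\frac{\Im\mb_j}{|\mb_j|}\Big)^4\lesssim\frac k{t^2}.
\end{equation}
The limits in \eqref{Kdef} exist, and with $\mb=\mb^0(w_0)$ we have
\begin{equation}\label{Kfact}
\log K=\log k+\V[S^0,\kappa,\mb]+O(t),\qquad\pi b=\tfrac12\arg\zeta'(w_0)+\B[S^0,\kappa,\mb]+O(t).
\end{equation}
The values of $\V$ and $\B$ in \eqref{Kfact} are $O(\log(2+1/t))$.
\end{lem}

\begin{proof}
By Harnack's inequality $\Im\mb^0_j(w)\asymp\Im\mb^0_j(w_0)$. The imaginary part of \eqref{qve} reads
\begin{equation}\label{imqve}
\Im\mb_j=|\mb_j|^2u_j,\qquad u=\Im w\,\1+S^0\Im\mb .
\end{equation}
Here $u_j\asymp q$, which gives the first three bounds in \eqref{msize}. Jensen's inequality for the measure representing each $\mb^0_j$, together with \eqref{Rezeta}, gives $\sum_j(\Im\mb_j^0(w_0))^2\le|\zeta'(w_0)|/(2t)=k/(tq)^2$. This is the fourth bound.

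Next let $z\in\hh$, $w=\omega(z)$ and $\mb=\mb^0(w)$. We have $(1-\mb^2S^0)\partial_w\mb^0=\mb^2\1$ and $(1-|\mb|^2S^0)\Im\mb=\Im w\,|\mb|^2\1$. The formula for the determinant of a rank one perturbation therefore gives
\[
\det(1-S\mb^2)=\zeta'(w)\det(1-S^0\mb^2),\qquad\det(1-S|\mb|^2)=\frac{\Im z}{\Im w}\det(1-S^0|\mb|^2).
\]
Since $\Re\zeta'(w)>0$, the first identity also holds for the logarithms, by continuity from $z=\i\infty$. Let $z\to E$. The diagonal terms in $\V$ and $\B$ differ by $O(t)$ between $S$ and $S^0$, and we obtain \eqref{Kfact}.

Finally, at $w_0$ we have $S^0|\mb|^2u\le(1-ct)u$. So the symmetric matrix $F=|\mb|S^0|\mb|$ has norm at most $1-ct$. By \eqref{msize}, $\tr F+\tr F^2\lesssim1$. Both logarithms of determinants for $S^0$ are thus bounded by $\sum_l\tr F^l/l\lesssim\log(2+1/t)$. The other terms of $\V$ and $\B$ are $O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
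Take $t=s_*/2$ and then $t=s_*/4$. In both cases $K\asymp k\asymp q^2/|1+tm'(E)|$, because $1/\zeta'(w_0)=\omega'(E)=1+tm'(E)$. Comparing the two cases gives
\begin{equation}\label{Ksize}
K\asymp q^2/(1+|m'(E)|).
\end{equation}
The rest of (i) follows from Lemma \ref{lem:fact} and $\sum_j(\Im\mb_j)^2\ge q^2/N$.

For (ii), fix $t=s_*/2$ and put $y=\Im w_0$. We first show that
\begin{equation}\label{crit}
r\le Aq\ \text{ and }\ \sup_{0<\eta\le r}\Im m(E+\i\eta)\le Aq\quad\Longrightarrow\quad K\ge c_Aqr .
\end{equation}
Let $r_0=c_0y|\zeta'(w_0)|/4\asymp K/q$; we may assume $r>r_0$. By Lemma \ref{lem:taylor}, $|\omega(E+\i r_0)-w_0|\le y$. The Schwarz--Pick lemma gives $|\omega'(E+\i\eta)|\le\Im\omega(E+\i\eta)/\eta\le C_Ay/\eta$ for $\eta\le r$. So $w=\omega(E+\i r)$ satisfies $D\le C_A(1+\log(r/r_0))$. Moreover $\Im w\ge y$, since $\Re\omega'>0$. Now \eqref{taylor} gives $r\le C_Ar_0(1+\log(r/r_0))^4$. Hence $r\le C_A'r_0$, which proves \eqref{crit}.

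Return to the normalization of $W$, and extend $\rho$ harmonically to $\hh$. Under (A), \cite[Theorem 4.1]{AEK} provides $\delta_*\asymp1$ such that $\rho\asymp1$ on the part of the support at distance at least $\delta_*$ from all edges and local minima. It also states that, for $0\le x,\eta\le\delta_*$,
\[
\rho(\tau\pm x+\i\eta)\asymp\frac{(x+\eta)^{1/2}}{(\Delta+x+\eta)^{1/6}}\qquad\text{or}\qquad\rho(\tau\pm x+\i\eta)\asymp\rho(\tau)+(x+\eta)^{1/3}.
\]
The first form holds on the support side of an edge $\tau$, where $\Delta\lesssim1$ is the adjacent gap and $\Delta=1$ at an outer edge. The second holds at an interior local minimum. If $\rho(E)\asymp1$, part (i) applies. Otherwise let $\tau$ be the nearest such point and $r=|E-\tau|$. Then $r\lesssim\rho(E)$, and $\rho\lesssim\rho(E)$ on the segments $[\tau,E]$ and $[E,E+\i r]$. By \eqref{crit}, $K\gtrsim N\rho(E)r\gtrsim N|\int_\tau^E\rho|$.
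\end{proof}

\section{Central limit theorem on large scales}\label{sec:clt}

We prove Proposition \ref{prop:global}, dropping the superscript $0$. We write $X=O_*(Y)$ if, for an absolute constant $C$ and every $p$, we have $\|X\|_p\le C_p\theta^CY$ whenever $\eta\ge C_p\theta^C$. With $u$ as in \eqref{imqve},
\begin{equation}\label{contr}
\eta\le u_j\lesssim\theta\eta,\qquad S|\mb|^2u=S\Im\mb\le(1-c/\theta)u,\qquad\sum_j|\mb_j|^2\le\theta,\qquad|\mb_j|\le1/\eta .
\end{equation}
For $s\in[0,1]$ define
\[
\mathbf w_s=w-a+(1-s)S\mb=-1/\mb-sS\mb,\qquad G=(\sqrt sH-\mathbf w_s)^{-1},\qquad\Gamma=\Im\tr G/\eta,
\]
and let $g$ be the vector of diagonal entries of $G$. At $s=0$ we have $G=\mb$, and at $s=1$ we have the resolvent in the proposition. Since $\Im\mathbf w_s\ge\eta$, we have $\|G\|\le1/\eta$, $\|Ge_j\|^2\le\Im G_{jj}/\eta$ and $\|G\|_{\HS}^2\le\Gamma$.

\subsection{Resolvent estimates}

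\begin{lem}\label{lem:one}
Uniformly in $s$ and in deterministic vectors $v$, we have $\Gamma=O_*(1)$ and
\[
G_{jl}-\delta_{jl}\mb_j=O_*(|\mb_j\mb_l|),\qquad\sum_jv_j(g_j-\mb_j)=O_*\Big(\frac{\|v\|_\infty}\eta\Big),\qquad\sum_{l\ne j}v_lG_{jl}=O_*\Big(\frac{|\mb_j|\|v\|_2}\eta\Big).
\]
\end{lem}

\begin{proof}
For a function $f$ of the entries, let $\osc_{jl}f$ be its largest change when $H_{jl}=H_{lj}$ is altered within its bounded range. We use the inequality $\|f-\ee f\|_p\le C_p\|(\sum_{j\le l}\osc_{jl}^2f)^{1/2}\|_p$ from \cite[Theorem 2]{BBLM}.

If the alteration adds $P$ to $\sqrt sH$, the new resolvent satisfies $\tilde G-G=-GPG+GP\tilde GPG$ and $\|\tilde Ge_j\|\lesssim\|Ge_j\|$. For any matrix $A$, with $Q=GAG$, it follows that
\[
|\tr A(\tilde G-G)|\lesssim|Q_{jl}|+|Q_{lj}|+\|Ge_l\||Q_{jj}|+\|Ge_j\||Q_{ll}|.
\]
Therefore
\begin{equation}\label{osc}
\sum_{j\le l}\sup|\tr A(\tilde G-G)|^2\lesssim(1+\Gamma)\|Q\|_{\HS}^2\le\|A\|^2\eta^{-2}(1+\Gamma)^2 .
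\end{equation}
So $\|\tr AG-\ee\tr AG\|_p\lesssim\|A\|\eta^{-1}\|1+\Gamma\|_p$ for deterministic $A$. Taking $A=1/\eta$ gives $\|1+\Gamma\|_p\le2(1+\ee\Gamma)$ for $\eta\ge C_p$.

For a set $I$ of one or two indices, let $G^{(I)}$ be the resolvent with these rows and columns removed, extended by zero. The matrix $G-G^{(j)}=Ge_je_j^TG/G_{jj}$ has trace norm at most $1/\eta$. Let $h_j$ be the $j$th column of $H$. By Schur's formula the block $G_I$ equals $(\mb_I^{-1}-\Upsilon)^{-1}$, where
\[
\Upsilon_{jl}=-\sqrt sH_{jl}+s\,h_j^TG^{(I)}h_l-s\delta_{jl}(S\mb)_j,\qquad j,l\in I .
\]
Hence
\begin{equation}\label{schur}
G_I=\mb_I+\mb_I(\Upsilon+\Upsilon G_I\Upsilon)\mb_I,\qquad\ee\Upsilon_{jj}=s\big(S(\ee g-\mb)\big)_j+O(1/\eta).
\end{equation}
Let $\lambda=\max_j|\ee g_j-\mb_j|/\Im\mb_j$, and suppose that $\lambda\le1/\eta$. Then $\ee\Gamma\le2\theta$, so $\Gamma=O_*(1)$. Also $|S(\ee g-\mb)|\le\lambda S\Im\mb\lesssim\theta$. The concentration bound above and the Hanson--Wright inequality \cite{RV} give $\Upsilon=O_*(1)$. As $\|G_I\|\le1/\eta$, we obtain
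\begin{equation}\label{Gjl}
G_{jl}-\delta_{jl}\mb_j=\mb_j\mb_l\big(\Upsilon_{jl}+O_*(1/\eta)\big).
\end{equation}
Take expectations for $j=l$ and use \eqref{contr}. This yields $\lambda\le(1-c/\theta)\lambda+C\theta^C\eta^{-2}$, so $\lambda\le C\theta^C\eta^{-2}\le1/(2\eta)$. Since $\lambda$ is continuous in $s$ and vanishes at $s=0$, this bound holds for all $s$.

The first estimate of the lemma is now \eqref{Gjl}. The second follows from concentration and $\sum_j|\ee g_j-\mb_j|\le\lambda\theta\eta$. For the third, write the sum as $-\sqrt s\,G_{jj}h_j^TG^{(j)}v$ and use $\|G^{(j)}v\|\le\|v\|_2/\eta$.
\end{proof}

At $s=1$ this is part (a) of the proposition.

\begin{lem}\label{lem:two}
Let $(G',\mu)$ be $(G,\mb^2)$ or $(\bar G,|\mb|^2)$. Then
\[
\sum_{j,l}S_{jl}G_{jl}G'_{jl}=\tr\big[S\mu(1-sS\mu)^{-1}\big]+O_*(1/\eta).
\]
\end{lem}

\begin{proof}
When one entry is altered, the left side changes by two linear terms and one quadratic term in $\tilde G-G$. The linear terms are covered by \eqref{osc}, with $A$ the entrywise product of $S$ and $G'$ or $G$; here $\|A\|\lesssim\Gamma^{1/2}$. The quadratic term is $O(\|Ge_j\|^2\|Ge_l\|^2)$, and the squares of these bounds sum to $O(\eta^{-4}\Gamma^2)$. So the left side equals its mean up to $O_*(1/\eta)$.

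Put $P_{jl}=\ee G_{jl}G'_{jl}$ and $\mathcal T=sS+s^2SPS$. For $j\ne l$, integration over the rows $j$ and $l$ gives $\ee\Upsilon_{jl}\Upsilon'_{jl}=\mathcal T_{jl}+O_*(1/\eta)$. By \eqref{Gjl} and \eqref{contr},
\[
P=\mu+\mu\mathcal T\mu+\E,\qquad\sum_{j,l}|\E_{jl}|=O_*(1/\eta).
\]
Thus $\mathcal T=sS+s^2S\mu S+s^2S\mu\mathcal T\mu S+O_*(1/\eta)$ entrywise. Without the error term, this equation is solved by $\mathcal T_*=(1-sS\mu)^{-1}sS$. By \eqref{contr}, the map $\mathcal T\mapsto S\mu\mathcal T\mu S$ contracts the norm $\max|\mathcal T_{jl}|/(u_ju_l)$ by the factor $1-c/\theta$. Hence $\mathcal T=\mathcal T_*+O_*(1/\eta)$ entrywise. The mean is therefore $\tr SP=\tr S\mu+\tr S\mu\mathcal T_*\mu+O_*(1/\eta)$, as claimed.
\end{proof}

\subsection{Calculation of the characteristic function}

Define
\[
L_s=\tr\log(\sqrt sH-\mathbf w_s)-\sum_j\log(1/\mb_j)-\tfrac s2\mb^TS\mb,\qquad e=\exp(\i\xi\Im L_s).
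\]
Then $L_0=0$. We also have $\Im L_1=U_0(w)$. Indeed, by \eqref{qve}, both $\sum_j\log(1/\mb_j)+\frac12\mb^TS\mb$ and $\int\log(x-w)\varrho_0(\d x)$ have derivative $-m_0(w)$, and their difference vanishes at $\i\infty$.

Let $\partial_{jl}$ be the derivative in the symmetric entry $(\sqrt sH)_{jl}$, and let $\kappa^{(r)}_{jl}$ be the $r$th cumulant of $H_{jl}$. The cumulant expansion gives
\begin{equation}\label{cum}
\partial_s\ee e=\i\xi\,\ee\Big[e\Im\big(g^TS\mb-\tfrac12\mb^TS\mb\big)\Big]+\sum_{j\le l}\sum_{r=2}^4\frac{s^{r/2-1}\kappa^{(r)}_{jl}}{2(r-1)!}\,\ee\,\partial_{jl}^re+\mathcal R .
\end{equation}
Here $|\mathcal R|\lesssim\sum_{j\le l}\ee\sup|\partial_{jl}^5e|$, with the supremum over the bounded range of the entry. Below we omit the factor $|\xi|(1+|\xi|)^4$ from error terms.

For $j\ne l$ put $x=G_{jl}$, $y=G_{jj}G_{ll}$ and $\pi_{jl}=|\mb_j\mb_l|$. Adding $h$ to the entry adds $\log((1+hx)^2-h^2y)$ to $L_s$. Hence
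\[
\partial_{jl}L_s=2x,\quad\partial^2_{jl}L_s=-2(y+x^2),\quad\partial^3_{jl}L_s=12xy+4x^3,\quad\partial^4_{jl}L_s=-12y^2+O_*(\pi_{jl}^3),
\]
and $\partial_{jl}^5L_s=O_*(\pi_{jl}^3)$. We used $x=O_*(\pi_{jl})$ and $y=\mb_j\mb_l(1+O_*(1/\eta))$. These bounds are uniform in the value of the entry, because altering it changes $\Upsilon$ by $O(1)$. On the diagonal, $\partial_{jj}^rL_s=O_*(|\mb_j|^r)$. By \eqref{contr}, the remainder $\mathcal R$ and the diagonal terms with $r\ge3$ are $O_*(1/\eta)$.

The terms with $r=2$, together with the first term in \eqref{cum}, equal the expectation of $e$ times
\begin{multline*}
\frac{\i\xi}2\Im\Big[-(g-\mb)^TS(g-\mb)-\sum_{j,l}S_{jl}G_{jl}^2+\sum_jS_{jj}g_j^2\Big]\\
-\frac{\xi^2}2\Big[\sum_{j,l}S_{jl}\big(|G_{jl}|^2-\Re G_{jl}^2\big)-\sum_jS_{jj}(\Im g_j)^2\Big].
\end{multline*}
The quadratic form in $g-\mb$ is $O_*(1/\eta)$ by Lemma \ref{lem:one}. The other sums are evaluated by Lemmas \ref{lem:one} and \ref{lem:two}.

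Up to $O_*(1/\eta)$, the terms with $r=3$ are linear combinations of $\ee[e\sum_{j\ne l}\kappa^{(3)}_{jl}\mb_j\mb_lG_{jl}]$ and of the same expression with some factors conjugated. For fixed $j$, the sum over $l$ is $O_*(|\mb_j|^2/\eta)$ by the last bound in Lemma \ref{lem:one}. So these terms are $O_*(1/\eta)$.

For $r=4$ we have $\partial_{jl}^4e=-12e\,(\i\xi\Im y^2+\xi^2(\Im y)^2)+O_*(\pi_{jl}^3)$. These terms contribute
\[
-\frac s2\sum_{j,l}\kappa_{jl}\Big(\i\xi\Im[\mb_j^2\mb_l^2]+\xi^2(\Im[\mb_j\mb_l])^2\Big)\ee e+O_*(1/\eta).
\]
Write $\V(s)=\V[sS,s^2\kappa,\mb]$ and $\B(s)=\B[sS,s^2\kappa,\mb]$. Altogether we have shown that
\begin{equation}\label{ode}
\partial_s\ee e=\big(\i\xi\B'(s)-\tfrac12\xi^2\V'(s)\big)\ee e+O_*\big(|\xi|(1+|\xi|)^4/\eta\big).
\end{equation}
The coefficient of $s^r$ in the determinant part of $\V(s)$ is $r^{-1}(\tr(S|\mb|^2)^r-\Re\tr(S\mb^2)^r)\ge0$. For $r=1$ it equals $2\sum S_{jj}(\Im\mb_j)^2$, and for $r=2$ it equals $\sum S_{jl}^2(\Im[\mb_j\mb_l])^2$. Since $\kappa_{jl}\ge-2S_{jl}^2$, we get $\V'\ge0$. Integrating \eqref{ode} proves (b). \qed

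\section{Dyson Brownian motion along characteristics}\label{sec:dbm}

In this section and the next we use the setting of Proposition \ref{prop:dbm} and assume \eqref{adm}. For independent standard Brownian motions $B_j$, the eigenvalues solve
\[
\d x_j=\sqrt2\,\d B_j+\sum_{l\ne j}\frac{\d s}{x_j-x_l}.
\]
Let $\W=\{|w-w_0|\le c_0T\}$ with $c_0$ small, and put
\[
r_s=T-s+k,\qquad J_s(w)=T\partial_wz_s(w)=T-s+s\zeta'(w),\qquad E_s=E+(T-s)\Re m_0(w_0).
\]
Thus $z_s(w_0)=E_s+\i\pi(T-s)$. Let $\N_s$ and $\bar\N_s$ be the distribution functions of $\sum_j\delta_{x_j(s)}$ and $\varrho_s$.

\begin{lem}\label{lem:geom}
For $0\le s\le T$ we have $|J_s|\asymp r_s$ on $\W$. The set $z_s(\W)$ is convex, has diameter $O(r_s)$, and contains a disc of radius $cr_s$ about $z_s(w_0)$. At its points $z$ with $\eta=\Im z>0$,
\begin{equation}\label{geom}
r_s\asymp\eta+k,\qquad\Im m_s\asymp1,\qquad|m_s'|\lesssim1/r_s,\qquad|\Im m_s-\eta m_s'|\lesssim k/r_s .
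\end{equation}
If $\tau=T-s\le k^{1/2}$ and $|u|\le k^{1/2}$, then
\begin{equation}\label{Nbar}
\bar\N_s(E_s+u)=\iota+u+O\big((u^2+\tau^2)/k\big).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:taylor}, $\Re\zeta'(w_0)>0$ and $|\zeta'(w_0)|\le2$. So $k\lesssim T$ and $|J_s(w_0)|\asymp r_s$. The same lemma gives $|\partial_wJ_s|\lesssim k/T$ on $\W$, so $J_s/J_s(w_0)=1+O(c_0)$ and $|(w-w_0)\partial_wJ_s/J_s|<1$. The last inequality is a standard criterion for $z_s$ to be univalent with convex image. This proves the first assertions.

Harnack's inequality gives $\Im m_0\asymp1$ on $\W$. At $z=z_s(w)$ we have $\eta=\Im\zeta(w)+(T-s)\Im m_0(w)$ and $|\Im\zeta(w)|\lesssim k$. Moreover
\begin{equation}\label{mprime}
m_s'(z)=\frac{1-\zeta'}{J_s}=-\partial_s\log J_s,\qquad\Im m_s-\eta m_s'=\frac{T\zeta'\Im m_0-(1-\zeta')\Im\zeta}{J_s}.
\end{equation}
Since $T|\zeta'|\asymp k$, this proves \eqref{geom}.

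Let $\bar L_s(z)=\int\log(x-z)\varrho_s(\d x)$, so that $\bar L_s'=-m_s$ and $\partial_s\bar L_s=-m_s^2/2$. It follows that $\Im\bar L_s(z_s(w_0))+\pi(T-s)\Re m_0(w_0)$ is constant in $s$. At $s=T$ it equals $-\pi\iota$. On the other hand,
\[
\Im\bar L_s(z_s(w_0))=-\pi\bar\N_s(E_s)-\int_0^{\pi\tau}\Re m_s(E_s+\i y)\,\d y .
\]
The bound $|m_s'|\lesssim1/k$ now gives $\bar\N_s(E_s)=\iota+O(\tau^2/k)$. It also gives $\varrho_s(E_s+u)=1+O((|u|+\tau)/k)$, and \eqref{Nbar} follows.
\end{proof}

\subsection{Local law}

Define
\[
\eta_*=k^{3\eps},\qquad\D_s=z_s(\W)\cap\{\Im z\ge\eta_*\},\qquad\psi=\psi_s(z)=r_s^{-4/5}+k^\eps/\Im z .
\]
Let $\sigma$ be the first time $s\le T$ at which $|\Delta_s|\ge\psi$ somewhere in $\D_s$, with $\sigma=\infty$ if there is none. By \eqref{adm}, $\sigma>0$. Put
\[
Q=\sum_j\Big(\Im\frac1{x_j-z}\Big)^2=\eta^2\sum_j|x_j-z|^{-4}=\frac{\Im g_s-\eta\Re g_s'}{2\eta}.
\]
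For $s\le\sigma\wedge T$ and $z$ within a bounded distance of $\D_s$, we claim that
\begin{equation}\label{apriori}
|\Delta_s|\lesssim\psi,\qquad|\Delta_s'|\lesssim\psi^{1/2}/\eta,\qquad\eta Q\lesssim(k/r_s)^{2/5},\qquad|g_s''|\lesssim\eta^{-2}(k/r_s)^{1/5}.
\end{equation}
Indeed, for $z\in\D_s$ we have $\Im g_s\lesssim1$. So $|\Delta_s'|\lesssim1/\eta$ and $|\Delta_s''|\lesssim1/\eta^2$ within distance $\eta/2$ of $z$. The convex set $\D_s$ has diameter at least $c\eta$, and hence contains a point at distance $c\eta\psi^{1/2}$ from $z$. Taylor's formula between these two points gives the bound on $\Delta_s'$. Both bounds extend to a bounded distance from $\D_s$ because $1/\eta\le\psi$. By \eqref{geom}, $\eta Q\lesssim k/r_s+\psi^{1/2}$, which gives the third bound. The fourth follows from the Cauchy--Schwarz inequality in the form $|g_s''|\le2\eta^{-2}(\eta Q\Im g_s)^{1/2}$.

\begin{lem}\label{lem:ll}
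$\pp(\sigma\le T)\le Ck^{-10}$.
\end{lem}

\begin{proof}
It\^o's formula gives
\begin{equation}\label{itoL}
\d\tr\log(H_s-z)=\sqrt2\sum_j\frac{\d B_j}{x_j-z}-\frac12(g_s^2+g_s')\,\d s .
\end{equation}
Differentiate in $z$ and evaluate along $z=z_s(w)$, where $w\in\W$. By \eqref{mprime},
\[
\d(J_s\Delta_s)=J_s\big(\Delta_s\Delta_s'+\tfrac12g_s''\big)\d s-\sqrt2J_s\sum_j\frac{\d B_j}{(x_j-z)^2}.
\]
Along this path $\d s\asymp-\d\eta$. Run it until its height is $\eta\ge\eta_*-1$, stopping earlier at $\sigma\wedge T$. By \eqref{apriori}, the integrated drift and the quadratic variation are at most constant multiples of
\[
\int_\eta^\infty(y+k)\Big[\frac1y\Big((y+k)^{-4/5}+\frac{k^\eps}y\Big)^{3/2}+\frac1{y^2}\Big(\frac k{y+k}\Big)^{1/5}\Big]\d y\lesssim\frac{\eta+k}\eta
\]
and
\[
\int_\eta^\infty\frac{(y+k)^2}{y^3}\Big(\frac k{y+k}\Big)^{2/5}\d y\lesssim\Big(\frac{\eta+k}\eta\Big)^2,
\]
respectively. The initial value is at most $k^{1/10}$.

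For each $y=2^l\eta_*$, $l\ge0$, choose a net in $\W$ of mesh $T(y+k)^{-3}$ with $O((y+k)^6)$ points. Run the characteristics from this net down to height $y-1$. By the exponential martingale inequality and a union bound, with probability $1-Ck^{-10}$ all the stopped martingales, for all $y$, stay below $(y+k)^{1+\eps/2}/y$.

Let $s\le\sigma\wedge T$, and let $z\in\D_s$ have $y\le\Im z<2y$. Since $|J_s|\lesssim y+k$, the point $z$ is within $O((y+k)^{-2})$ of a characteristic of the net. On the above event we therefore have
\[
|\Delta_s(z)|\lesssim k^{1/10}/r_s+r_s^{\eps/2}/\Im z .
\]
The first term is $o(r_s^{-4/5})$. The second is $o(k^\eps/\Im z)$ if $r_s\le k^{3/2}$. Otherwise $\Im z\asymp r_s$, and it is $o(r_s^{-4/5})$. Thus $|\Delta_s|\le\psi/2$ up to time $\sigma\wedge T$, and continuity forces $\sigma=\infty$.
\end{proof}

\subsection{The log-determinant and rigidity}

\begin{lem}\label{lem:U}
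Let $|\beta|\le k^{1/2}$, $z=z_s(w_0)+\beta$ and $\eta_s=\Im z$. As long as $s\le\sigma\wedge T$ and $\eta_s\ge\eta_*$,
\[
\d[U_s(z)]=\d\M-\tfrac12\Im m_s'\,\d s+\E_1\d s,\qquad\d\M=\sqrt2\sum_j\Im\frac{\d B_j}{x_j-z},
\]
and $\d\langle\M\rangle=2Q\,\d s=(\Im m_s/\eta_s-\Re m_s'+\E_2)\d s$. The errors satisfy $\int_0^s(|\E_1|+|\E_2|)\lesssim k^{-1/4}+k^\eps\eta_s^{-1/2}$.
\end{lem}

\begin{proof}
By \eqref{itoL} and $\partial_s\bar L_s=-m_s^2/2$,
\[
\E_1=\Im\big[-\tfrac12\Delta_s^2-\tfrac12\Delta_s'+\Delta_s(m_0(w_0)-m_s(z))\big],\qquad\E_2=\Im\Delta_s/\eta_s-\Re\Delta_s' .
\]
By \eqref{geom} and \eqref{apriori}, both are $O(\psi^2+\psi^{1/2}/\eta_s+\psi k^{1/2}/r_s)$. Integrate, using $\d s=-\d\eta_s/\pi$ and $r_s\asymp\eta_s+k$.
\end{proof}

We center the particles by setting $y_j(s)=x_{i+j}(s)-E_s$.

\begin{lem}\label{lem:rig}
With probability $1-Ck^{-10}$, we have $\sigma=\infty$ and the following holds for all $s\in[T-k^{1/2},T]$, with $A=Ck^{3\eps}$:
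\begin{equation}\label{rig}
|y_j(s)-j|\le A\quad(|j|\le\tfrac12k^{1/2}),\qquad\sum_{|j|>R}y_j(s)^{-2}\lesssim1/R\quad(2A\le R\le\tfrac12k^{1/2}).
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:U} with $\beta=\i k^{1/2}$. The initial value is $O(k^\eps)$ by \eqref{adm}. By \eqref{geom}, $|\Im m_s'|\lesssim k/r_s^2$, so the drift contributes $O(1)$. By \eqref{apriori}, $\langle\M\rangle\lesssim\log k$. With the stated probability we thus have $\sigma=\infty$ and $|U_s(z_s(w_0)+\beta)|\lesssim k^\eps$ for all $s$.

Let $T-s\le k^{1/2}$ and $|u|\le k^{1/2}$. Integrate $|\nabla U_s|=|\Delta_s|\le\psi$ from that point, first horizontally and then vertically, to $z=E_s+u+\i\eta_*$. This gives $|U_s(z)|\lesssim k^\eps\log k$. For all real $x$,
\[
\Big|\Im\log(x-z)+\pi1_{\{x\le\Re z\}}+\eta_*\Re\frac1{x-z}\Big|\lesssim\eta_*\Im\frac1{x-z}.
\]
Integrating against both measures, we get $|\N_s-\bar\N_s|(E_s+u)\lesssim|U_s(z)|+\eta_*|\Delta_s(z)|+\eta_*\lesssim\eta_*$. With \eqref{Nbar} this proves the first bound. The sum in the second is $O(\Im g_s(E_s+\i R)/R)$.
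\end{proof}

\begin{lem}\label{lem:entries}
Let $w\in\W$ satisfy $\Im z_T(w)\ge\eta_*$, and put $G_s=(H_s-z_s(w))^{-1}$ and $I_j(s)=\Im(G_s)_{jj}$. For $p\ge2$,
\[
\big\|1_{\{\sigma=\infty\}}(G_T-G_0)_{jl}\big\|_p\lesssim\sqrt{I_j(0)I_l(0)} .
\]
\end{lem}

\begin{proof}
It\^o's formula gives $\d G=-G(\d\mathsf B)G+(\Delta_sG^2+G^3)\d s$. We have $\|Ge_j\|^2=I_j/\eta$. So, before $\sigma$, the drift of $G_{jl}$ is at most $(\psi/\eta+\eta^{-2})\sqrt{I_jI_l}$, and its quadratic variation grows at rate at most $2I_jI_l/\eta^2$. The deterministic function $\psi/\eta+\eta^{-2}$ has bounded integral along the characteristic. It\^o's formula for $I_j^p$ and Gr\"onwall's inequality give $\ee I_j(s\wedge\sigma)^p\lesssim I_j(0)^p$. The claim follows from the Burkholder--Davis--Gundy and Minkowski inequalities.
\end{proof}

\section{Homogenization: proof of Proposition \ref{prop:dbm}}\label{sec:homog}

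We need two facts about a diagonal matrix plus a GOE. The first says that remote entries only cause a shift.

\begin{lem}\label{lem:far}
Let $R$ be a large integer and $1\le\tau\le R^{1/25}$. Let $(y_j)$ be a finite nondecreasing sequence, indexed by an interval of integers containing $[-R,R]$. Suppose that $|y_j-j|\le R^{1/2}$ for $|j|\le R$, and that $\sum_{|j|>R}y_j^{-2}\lesssim1/R$. Put $\chi=\sum_{|j|>R}1/y_j$. Let $D$ be the block of $\diag(y)+\sqrt\tau\,\GG$ with indices in $[-R,R]$. With probability $1-CR^{-1/50}$, the eigenvalue of $\diag(y)+\sqrt\tau\,\GG+\tau\chi$ with label $0$ is within $R^{-1/20}$ of $\med(D)$.
\end{lem}

\begin{proof}
The block with indices $|j|>R$ has the law of $A_\tau$, where $A_s=\diag(y_j)_{|j|>R}+\mathsf B_s+s\chi$. By It\^o's formula, the drift of $Z_p=\tr A_s^{-p}$ is
\[
p(Z_1-\chi)Z_{p+1}+\frac p2\sum_{l=2}^pZ_lZ_{p+2-l}+\frac{p(p+1)}2Z_{p+2}.
\]
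Stop when $|Z_1-\chi|=R^{-1/2}$ or $Z_2=R^{-49/50}$. For even $p$, H\"older's inequality bounds the drift before this time by $C_pR^{-49/50}Z_p$. So the stopped processes satisfy $\ee Z_p\lesssim R^{1-p}$ up to time $\tau$. The martingale part of $Z_1$ has quadratic variation $2\int Z_4$, and hence $\ee|Z_1-\chi|\lesssim\tau R^{-147/100}$. By Markov's inequality, with probability $1-CR^{-1/50}$ the process is not stopped and $Z_{100}(\tau)\le R^{-98}$. In that case $A=A_\tau$ has as many negative eigenvalues as there are indices $j<-R$, and
\[
|\tr A^{-1}-\chi|\le R^{-1/2},\qquad\|A^{-1}\|^2_{\HS}\le R^{-49/50},\qquad\|A^{-1}\|\le R^{-49/50}.
\]

With probability $1-\e^{-cR}$ we have $\|D-\diag(j)\|\lesssim\sqrt{\tau R}$. Condition on $A$ and $D$, and let $\lambda=\med(D)\pm R^{-1/20}$. Then $|\lambda|\lesssim\sqrt{\tau R}$, so $A-\lambda$ has the same signature as $A$. Let $\sqrt\tau P$ be the off-diagonal block; $P$ has independent standard Gaussian entries. After subtracting $\lambda$, the Schur complement of $A-\lambda$ is
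\[
D-\E-\lambda,\qquad\E=\tau\big(P^T(A-\lambda)^{-1}P-\chi\big).
\]
By additivity of the signature, it suffices to show that $|\med(D-\E)-\med(D)|<R^{-1/20}$ for both choices of $\lambda$.

Let $\Pi_r$ be the projection onto the coordinates $|j|\le r$, and write $M=(A-\lambda)^{-1}$. The Hanson--Wright inequality and a net give $\|\Pi_r(P^TMP-\tr M)\Pi_r\|\lesssim\sqrt r\|M\|_{\HS}+r\|M\|$ with probability $1-\e^{-cr}$. Also $|\tr M-\chi|\lesssim R^{1/50}\sqrt{\tau/R}$. Hence
\[
\|\Pi_r\E\Pi_r\|\lesssim\tau R^{1/50}\sqrt{r/R},\qquad r\in\{R^{2/3},R\}.
\]
Let $u$ be a unit eigenvector for $\med(D-\alpha\E)$, where $0\le\alpha\le1$. The eigenvalue equation gives $\|\diag(j)u\|\lesssim\sqrt{\tau R}$. So $\|(1-\Pi_r)u\|\lesssim\sqrt\tau R^{-1/6}$ for $r=R^{2/3}$. Therefore $|u^T\E u|\lesssim\tau^{3/2}R^{1/50-1/6}=o(R^{-1/20})$. Since $\partial_\alpha\med(D-\alpha\E)=-u^T\E u$ for almost every $\alpha$, the proof is complete.
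\end{proof}

The second fact says that the nearby entries matter only through their local averages.

\begin{lem}\label{lem:avg}
Let $F\in C^1$ with $|F'|\le1$, let $1\le\tau\le R$ and $A,h\ge1$. For $v\in\ell^\infty(\mathbb Z)$ put
\[
\Phi(v)=\ee F\big(\med(\diag(j+v_j)_{|j|\le R}+\sqrt\tau\,\GG)\big).
\]
Let $\varphi\ge0$ be an even function on $\mathbb Z$ with $\sum_j\varphi(j)=1+O(1/h)$ and $\sum_j|j|\varphi(j)\lesssim h$. If $\|v\|_\infty\le A$, then
\[
|\Phi(v)-\Phi(\varphi*v)|\lesssim A/h+A^2h\sqrt{(\log R)/\tau}.
\]
\end{lem}

\begin{proof}
The function $\Psi(X)=\ee F(\med(X+\sqrt\tau\,\GG))$ on symmetric matrices is smooth and orthogonally invariant. For $j\ne l$ put $\Omega=e_je_l^T-e_le_j^T$ and $P=e_je_l^T+e_le_j^T$. Invariance gives $D\Psi(X)[\Omega X-X\Omega]=0$ for all $X$. Differentiate this in the direction $P$ at a diagonal matrix $X$. With $p_j=\partial\Psi/\partial X_{jj}$, we get
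\[
2(p_j-p_l)=(X_{jj}-X_{ll})D^2\Psi(X)[P,P].
\]
Let $\lambda$ be the median eigenvalue of $X+\sqrt\tau\,\GG$ and $u$ its unit eigenvector. First order perturbation theory and Gaussian integration by parts give
\[
p_j=\ee[F'(\lambda)u_j^2],\qquad D^2\Psi(X)[P,P]=2\tau^{-1/2}\ee[\GG_{jl}F'(\lambda)u_ju_l].
\]
Let $X$ lie on the segment between the diagonal matrices for $v$ and $\varphi*v$. Then $|X_{j+1,j+1}-X_{jj}|\lesssim A$, and so
\[
\sum_{-R\le j<R}|p_{j+1}-p_j|\lesssim A\tau^{-1/2}\,\ee\max_j|\GG_{j,j+1}|\lesssim A\sqrt{(\log R)/\tau}.
\]
Since $\|p\|_1\le1$, some $|p_j|$ is at most $1/R$. The same bound therefore holds for the total variation of $p$ extended by zero to $\mathbb Z$. Consequently $\|p-\varphi*p\|_1\lesssim1/h+hA\sqrt{(\log R)/\tau}$. The derivative of $\Phi$ along the segment is $\langle p,\varphi*v-v\rangle=\langle\varphi*p-p,v\rangle$, and the lemma follows.
\end{proof}

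\begin{proof}[Proof of Proposition \ref{prop:dbm}]
Set
\[
h=n^{1/2000},\quad\tau_2=h^4,\quad R=\lceil h^{100}\rceil,\quad\tau_1=2\pi^{-2}n^{1/10},\quad s_1=T-\tau_1,\quad s_2=T-\tau_2 .
\]
We work on the event of Lemma \ref{lem:rig}; note that $A\le h^{1/50}$. We discard further events of probability $O(n^{-c})$ without comment.

\emph{Step 1: times up to $s_1$.} Let $U^*=U_{s_1}(z_{s_1}(w_0))$, and apply Lemma \ref{lem:U} with $\beta=0$. By \eqref{mprime}, $\int_0^{s_1}m_s'\,\d s=-\log(J_{s_1}/T)$, and $J_{s_1}=T\zeta'(w_0)(1+O(\tau_1/k))$. Also $\int_0^{s_1}\Im m_s\,\d s/\eta_s=\log(T/\tau_1)$. Hence
\[
U^*=U_0(w_0)+\tfrac12\arg\zeta'(w_0)+\M_{s_1}+O(n^{-1/30}),\qquad\langle\M\rangle_{s_1}=\log(k/n^{1/10})+O(n^{-1/30}).
\]
Write $\M$ as a time-changed Brownian motion. Then $\M_{s_1}$ is within $n^{-1/100}$ of a centered Gaussian of variance $\log(k/n^{1/10})$.

\emph{Step 2: times from $s_1$ to $s_2$.} Extend $(B_l)$ to an independent family indexed by $\mathbb Z$. For integers $|j|\le R$ and $y\in\{h,2h\}$ put
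\[
\Theta(j,y)=\sqrt2\sum_{l\in\mathbb Z}\int_{s_1}^{s_2}\Im\frac{\d B_{i+l}(s)}{l-j-\i(y+\pi(s_2-s))},\qquad\Theta_j=\frac{2\Theta(j,h)-\Theta(j,2h)}\pi .
\]
The law of $(\Theta_j)$ depends only on $n$, and this vector is independent of $U^*$. With an independent $\GG$, define
\[
Y_n=\med\big(\diag(j+\Theta_j)_{|j|\le R}+\sqrt{\tau_2}\,\GG\big).
\]
Apply Lemma \ref{lem:U} on $[s_1,s_2]$ with $\beta=j+\i(y-\pi\tau_2)$. The initial value differs from $U^*$ by $O(k^\eps R/\tau_1)$. The drift contributes $O(\tau_1/k+k^\eps h^{-1/2})$. By \eqref{rig}, the difference between the increment of $\M$ and $\Theta(j,y)$ has quadratic variation at most
\[
C\int_h^{C\tau_1}\big(A^2\eta^{-3}+\eta^2k^{-3/2}\big)\d\eta\lesssim A^2/h^2 .
\]
The exponential martingale inequality and a union bound give, for all such $j$ and $y$,
\begin{equation}\label{field}
U_{s_2}(E_{s_2}+j+\i y)=U^*+\Theta(j,y)+O(h^{-1/3}).
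\end{equation}

\emph{Step 3: local averages at time $s_2$.} Put $v_l=y_l(s_2)-l$ for $|l|\le\frac12k^{1/2}$, and $v_l=0$ otherwise. Consider the probability density
\[
\varphi(u)=\frac2\pi\Im\frac1{u-\i h}-\frac1\pi\Im\frac1{u-2\i h}=\frac{6h^3}{\pi(u^2+h^2)(u^2+4h^2)}.
\]
Integration by parts gives
\[
\frac{2U_{s_2}(E_{s_2}+j+\i h)-U_{s_2}(E_{s_2}+j+2\i h)}\pi=\int\varphi(u-j)(\bar\N_{s_2}-\N_{s_2})(E_{s_2}+u)\,\d u .
\]
For $|u|\ge\frac14k^{1/2}$, both counting functions are $i+O(u^2k^{-1/2})$. This holds because $\Im g_{s_2}/\eta$ and $\Im m_{s_2}/\eta$ decrease in $\eta$ along the line $\Re z=E_{s_2}$, and are $O(k^{-1/2})$ at $\eta=\frac14k^{1/2}$. So this region contributes $O(h^3/k)$. In the remaining region we use \eqref{Nbar} and
\[
\N_{s_2}(E_{s_2}+u)=i+\lfloor u\rfloor-\sum_l\big(1_{\{l\le u\}}-1_{\{l+v_l\le u\}}\big).
\]
Since $\|\varphi'\|_1\lesssim1/h$, the average of $u-\lfloor u\rfloor$ is $\frac12+O(1/h)$. For the same reason, the sum over $l$ contributes $(\varphi*v)_j+O(A^2/h)$, where the convolution is on $\mathbb Z$. The integral therefore equals $(\varphi*v)_j-d+O(A^2/h)$. By \eqref{field},
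\begin{equation}\label{avg}
(\varphi*v)_j=U^*/\pi+d+\Theta_j+O(h^{-1/3}),\qquad|j|\le R .
\end{equation}

\emph{Step 4: times from $s_2$ to $T$.} Condition on the process up to time $s_2$, and write $y_j=y_j(s_2)$. By orthogonal invariance, $x_i(T)-E$ has the law of the eigenvalue with label $0$ of
\[
\diag(y)+\sqrt{\tau_2}\,\GG+\tau_2\Re m_0(w_0).
\]
To compare $\Re m_0(w_0)$ with $\chi=\sum_{|j|>R}1/y_j$, take $\eta=R^{2/3}$. The local law and \eqref{geom} give
\[
\sum_j\frac{y_j}{y_j^2+\eta^2}=\Re m_0(w_0)+O(A/\eta).
\]
By \eqref{rig} and symmetry, the terms $|j|\le R$ sum to $O(A/\eta)$. The others sum to $\chi+O(\eta^2/R^2)$. Thus $\tau_2|\chi-\Re m_0(w_0)|\lesssim1/h$.

Let $F\in C^1$ with $|F|,|F'|\le1$. By Lemma \ref{lem:far}, the conditional expectation of $F(x_i(T)-E)$ is $\Phi(v)+O(1/h)$. By Lemma \ref{lem:avg}, this is $\Phi(\varphi*v)+O(h^{-1/3})$. Now \eqref{avg} and Weyl's inequality give
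\[
\ee F(x_i(T)-E)=\ee F(Y_n+d+U^*/\pi)+O(n^{-c}),
\]
where $Y_n$ and $U^*$ are independent. By Step 1 we may replace $U^*$ by its Gaussian approximation. The resulting variable has a bounded density. Taking for $F$ rescaled smooth step functions, we obtain the bound in Kolmogorov distance with a smaller $c$.
\end{proof}

\section{Single eigenvalue fluctuations for Gaussian divisible ensembles}\label{sec:gde}

We first apply Proposition \ref{prop:dbm} to the GOE. Let $n'$ be odd, and take $H_0=0$, $\varrho_0=n'\delta_0$, $T=n'/\pi^2$, $E=0$ and $i=(n'+1)/2$. Then $w_0=\i\pi T$, $\zeta'(w_0)=2$, $k=n'$ and $d=U_0=\Delta_0=0$. Also $x_i(T)$ has the law of $X_{n'}$. Hence
\begin{equation}\label{goe}
\dK\Big(X_{n'},\ Y_n+\frac1\pi\sqrt{\log(n'/n^{1/10})}\,Z\Big)\le Cn^{-c},\qquad n\le n'\le n^2 .
\end{equation}

Now let $H,E,K,n,i$ be as in Theorem \ref{thm:main}. Put $t=K^{-\delta}$, and define $S^0,q,w_0,k$ as in Section \ref{sec:qve}. By Lemma \ref{lem:fact}, we can fix $\delta>0$ so small that $K^{9/10}\le k\le K^{11/10}$ and $t^{-C_1-1}\le K^{1/100}$. By \eqref{Ksize}, $q\gtrsim K^{1/2}$. Fix $\eps=\min\{10^{-6},\delta/100,\nu/100\}$.

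We choose a matrix $H^0$ with bounded entries as follows. Let $\mu_2,\mu_3,\mu_4$ be the central moments of $H_{jl}$, and put $\mu=\mu_2-t$. Let $\alpha_\pm>0$ solve
\[
\alpha_+-\alpha_-=\mu_3/\mu,\qquad\alpha_+\alpha_-=\mu_4/\mu_2-\mu_3^2/\mu_2^2 .
\]
The last quantity is at least $\mu_2$ by the Cauchy--Schwarz inequality. So we may let $H^0_{jl}$ equal $\pm\alpha_\pm$ with probability $\mu/(\alpha_\pm(\alpha_++\alpha_-))$, and zero otherwise. Its first four moments are $0$, $\mu$, $\mu_3$ and $\mu_4+O(t)$. Define
\[
\tilde H=H^0+a+\sqrt t\,\GG .
\]
The off-diagonal entries of $H$ and $\tilde H$ have the same first three moments, and their fourth moments differ by $O(t)$. The diagonal entries have the same means, and their variances differ by $t$.

\begin{prop}\label{prop:gde}
The variable $\tilde X=\varrho(E)(\lambda_i(\tilde H)-E)$ satisfies
\[
\dK\big(\tilde X,X_n+b(E)+d\big)\le CK^{-c},\qquad\pp(|\tilde X|>Ck^{3\eps})\le CK^{-c}.
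\]
\end{prop}

\begin{proof}
Multiply all matrices by $\varrho(E)$. We are then in the setting of Proposition \ref{prop:dbm}, with $H_0=\varrho(E)(H^0+a)$ and $T=t\varrho(E)^2$. The values of $k$, $\zeta'(w_0)$ and $U_0(w_0)$ are unchanged.

On the disc $|w-w_0|\le\frac34tq$, Proposition \ref{prop:global} applies with $\theta\asymp1/t$ and $\eta\asymp tq$. Part (a), Cauchy's formula and Markov's inequality show that the first condition in \eqref{adm} holds with probability $1-CK^{-c}$. Part (b) and Fourier inversion give, for every $\varsigma\ge1$,
\begin{equation}\label{U0}
\dK\big(U_0(w_0)+\varsigma Z,\ \B^0+\sqrt{\V^0+\varsigma^2}\,Z\big)\le CK^{-c}.
\end{equation}
Since $\kappa^0=\kappa+O(t)$, Lemma \ref{lem:fact} gives
\[
\V^0=\log(K/k)+O(t),\qquad\B^0+\tfrac12\arg\zeta'(w_0)=\pi b(E)+O(t).
\]
In particular $\V^0+|\B^0|\lesssim\log K$. So \eqref{U0} with $\varsigma=1$ shows that the second condition in \eqref{adm} also holds with probability $1-CK^{-c}$.

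Condition on $H^0$ and apply Proposition \ref{prop:dbm}. Then use \eqref{U0} with $\varsigma^2=\log(k/n^{1/10})$. We obtain
\begin{equation}\label{Xi}
\dK(\tilde X,\Xi)\le CK^{-c},\qquad\Xi=Y_n+b(E)+d+\frac1\pi\sqrt{\log(n/n^{1/10})}\,Z .
\end{equation}
The first claim follows from \eqref{goe} with $n'=n$. The second is Lemma \ref{lem:rig} at time $T$.
\end{proof}

\section{Removal of the Gaussian component: proof of Theorem \ref{thm:main}}\label{sec:removal}

We keep the notation of Section \ref{sec:gde}. Put
\[
\eta_1=k^{4\eps}/\varrho(E),\qquad\eta_2=k^{-\eps}/\varrho(E),\qquad z_1=E+\i\eta_1,\qquad\mb=\mb(z_1).
\]
By Lemma \ref{lem:geom}, after rescaling, $\omega(z_1)$ lies in $\W$. In particular \eqref{msize} holds for $\mb$. Fix an even integer $p\ge5/\eps$. For an arbitrary symmetric matrix $M$ define
\[
\hat G(z)=|\mb|^{-1/2}(M-z)^{-1}|\mb|^{-1/2},\qquad\Lambda(M)=\sum_{j,l}\big|\hat G_{jl}(z_1)-\delta_{jl}\mb_j/|\mb_j|\big|^p .
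\]

\begin{lem}\label{lem:Lambda}
$\pp(\Lambda(\tilde H)>K^5)\le CK^{-c}$.
\end{lem}

\begin{proof}
Let $G^0=(H^0+a-\omega(z_1))^{-1}$. Since $t^{-C_1}\le q$, Proposition \ref{prop:global}(a) and \eqref{msize} give
\[
\|G^0_{jl}-\delta_{jl}\mb_j\|_p\lesssim(\Im\mb_j\Im\mb_l)^{1/2}.
\]
Let $\Omega$ be the event that \eqref{adm} holds and $\sigma=\infty$. It has probability $1-CK^{-c}$. Lemma \ref{lem:entries}, applied conditionally on $H^0$, shows that the same bound holds on $\Omega$ for $(\tilde H-z_1)^{-1}$. By \eqref{msize},
\[
\ee[1_\Omega\Lambda(\tilde H)]\lesssim\Big(\sum_j(\Im\mb_j/|\mb_j|)^{p/2}\Big)^2\lesssim(k/t^2)^2\le K^4 .
\]
Markov's inequality finishes the proof.
\end{proof}

Let $|E'-E|\le\eta_1$. Let $f$ be a smooth nonincreasing function that drops from $1$ to $0$ on $[E',E'+\eta_2]$, with $|f^{(r)}|\le C_r\eta_2^{-r}$. Let $\chi$ be a fixed smooth nondecreasing function that rises from $0$ to $1$ on $[0,1]$. Set
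\[
\mathcal F_1(M)=\chi\big(\tr f(M)-i+1\big),\qquad\mathcal F_2(M)=\chi\big(2-\Lambda(M)/K^5\big).
\]
Then
\begin{equation}\label{sandwich}
1_{\{\lambda_i(M)\le E'\}}\le\mathcal F_1(M)\le1_{\{\lambda_i(M)\le E'+\eta_2\}}.
\end{equation}

\begin{lem}\label{lem:der}
Let $\mathcal F$ be $\mathcal F_2$ or $\mathcal F_1\mathcal F_2$. For every symmetric $M$ and $1\le r\le5$,
\[
|\partial_{jl}^r\mathcal F(M)|\lesssim K^{7\eps r}|\mb_j\mb_l|^{r/2}.
\]
\end{lem}

\begin{proof}
We may assume that $\Lambda(M)\le2K^5$. Then the entries of $\hat G(z_1)$, and the $\ell^p$ norms of its rows, are $O(K^{5/p})\le O(K^\eps)$. Let $P$ be the symmetric matrix unit at $(j,l)$. We have
\[
\partial_{jl}^r\hat G=(-1)^rr!\,|\mb_j\mb_l|^{r/2}(\hat GP)^r\hat G .
\]
At $z_1$, the entrywise $\ell^p$ norm of $(\hat GP)^r\hat G$ is $O(K^{5(r+1)/p})$. By H\"older's inequality, $|\partial_{jl}^r\Lambda|/K^5\lesssim K^{\eps r}|\mb_j\mb_l|^{r/2}$.

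If $|\Re z-E|\le2\eta_1$ and $0<y=\Im z\le\eta_1$, the spectral decomposition gives
\[
|\hat G_{jl}(z)-\hat G_{jl}(z_1)|\lesssim\frac{\eta_1}y\big(\Im\hat G_{jj}(z_1)\Im\hat G_{ll}(z_1)\big)^{1/2}\lesssim\frac{K^\eps\eta_1}y .
\]
Hence $|\partial_{jl}^r\tr\log(M-z)|\lesssim(K^\eps\eta_1/y)^r|\mb_j\mb_l|^{r/2}$. Let $\tilde\phi$ be an almost analytic extension of $\phi=-f'$, supported in $[E',E'+\eta_2]+\i[0,\eta_2]$, with $|\bar\partial\tilde\phi|\lesssim y^5\eta_2^{-7}$. Green's theorem gives
\[
\tr f(M)=-\frac1\pi\Im\int\phi(x)\tr\log(M-x-\i0)\,\d x=-\frac2\pi\Re\int_\hh\bar\partial\tilde\phi(z)\tr\log(M-z)\,\d x\,\d y .
\]
So $|\partial_{jl}^r\tr f(M)|\lesssim(K^\eps\eta_1/\eta_2)^r|\mb_j\mb_l|^{r/2}$, and $K^\eps\eta_1/\eta_2\le K^{7\eps}$. The chain and product rules complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replace the entries of $H$ by those of $\tilde H$ one at a time, expanding $\mathcal F$ about the common mean of the two entries. For an off-diagonal entry, expand to fourth order. If $x$ is the entry and $y=|x||\mb_j\mb_l|^{1/2}$, the remainder is at most $CK^{35\eps}\min\{y^4,y^5\}\le CK^{35\eps}y^{4+\nu}$. For a diagonal entry, expand to second order. By the moment matching and \eqref{msize},
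\begin{align*}
|\ee\mathcal F(H)-\ee\mathcal F(\tilde H)|&\lesssim K^{35\eps}\Big(\sum_{j,l}\big(t|\mb_j\mb_l|^2+|\mb_j\mb_l|^{2+\nu/2}\big)+\sum_j\big(t|\mb_j|^2+|\mb_j|^3\big)\Big)\\
&\lesssim K^{35\eps}(t+q^{-\nu})\lesssim K^{-c}.
\end{align*}
Taking $\mathcal F=\mathcal F_2$ and using Lemma \ref{lem:Lambda}, we find that $\ee[1-\mathcal F_2]\lesssim K^{-c}$ for both matrices. Taking $\mathcal F=\mathcal F_1\mathcal F_2$ then gives $|\ee\mathcal F_1(H)-\ee\mathcal F_1(\tilde H)|\lesssim K^{-c}$.

Let $X=\varrho(E)(\lambda_i(H)-E)$. By \eqref{sandwich}, for $|x|\le k^{4\eps}/2$,
\[
\pp(\tilde X\le x-k^{-\eps})-CK^{-c}\le\pp(X\le x)\le\pp(\tilde X\le x+k^{-\eps})+CK^{-c}.
\]
The variable $\Xi$ in \eqref{Xi} has a bounded density, so $|\pp(X\le x)-\pp(\tilde X\le x)|\lesssim K^{-c}$ for these $x$. The tail bound in Proposition \ref{prop:gde} and monotonicity extend this to all $x$. The theorem now follows from Proposition \ref{prop:gde}.
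\end{proof}

\section{Gaussian approximation and the counting function}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
By Theorem \ref{thm:main}, it suffices to prove the estimate for $X_n$. From \eqref{goe} we get
\begin{equation}\label{semi}
\dK\big(X_{n'},X_n+\pi^{-1}\sqrt{\log(n'/n)}\,Z\big)\le Cn^{-c}\qquad\text{for odd }n\le n'\le n^2 .
\end{equation}
Let $\mu_l$ be the law of $X_{3^l}$. Let $\phi_v$ and $\Phi_v$ be the centered Gaussian density and distribution function of variance $v$, and put $v_0=\pi^{-2}\log3$. Define $\nu_0=\mu_0-\delta_0$, and $\nu_l=\mu_l-\mu_{l-1}*\phi_{v_0}$ for $l\ge1$.

The distribution function $D_l$ of $\nu_l$ is odd almost everywhere, and $|D_l|\lesssim3^{-cl}$ by \eqref{semi}. For the GOE, $|X_n|\le n^\alpha$ outside an event of probability $O(n^{-D})$, for any $\alpha,D>0$ \cite{EYY}. Together with the moment bounds for the norm, this gives $\ee X_n^8\le C_\alpha n^\alpha$. Hence $\int(1+|y|)^3|D_l(y)|\,\d y\lesssim3^{-c'l}$ for some $c'>0$.

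Let $v=\pi^{-2}\log n$ and $L=\lceil\frac12\log_3n\rceil$. By \eqref{semi}, the law of $X_n$ is within $O(n^{-c})$ in $\dK$ of
\[
\mu_L*\phi_{v-Lv_0}=\phi_v+\sum_{l=0}^L\nu_l*\phi_{v-lv_0}.
\]
All the variances here are at least $v/3$. Put $\alpha_l=-2\int yD_l(y)\,\d y$. By Taylor's formula and the oddness of $D_l$, the distribution function of the $l$th summand is
\[
\int D_l(y)\phi_{v-lv_0}(x-y)\,\d y=\tfrac12\alpha_l\phi_v'(x)+O\big((1+l)3^{-c'l}v^{-2}\big).
\]
With $v_*=\sum_{l\ge0}\alpha_l$, we conclude that
\[
\pp(X_n\le x)=\Phi_v(x)+\tfrac12v_*\phi_v'(x)+O(v^{-2})=\Phi_{v+v_*}(x)+O(v^{-2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
For large $K$, \eqref{Nbar} shows that every integer $i$ with $|i-\iota|\le\log K$ lies in $[1,N]$. Since $\{\N(E)\ge i\}=\{\lambda_i\le E\}$, Corollary \ref{cor:rate} gives, for these $i$,
\[
\pp(\N(E)\ge i)=\Phi_{\pi^{-2}\log K+v_*}\big(\iota-i+\tfrac12-b(E)\big)+O((\log K)^{-2}).
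\]
The first assertion follows from this, the bound $|b|\le C$ and monotonicity.

For the second, suppose that $K(E)\le A$. We add a bounded number of rows so that the effective dimension at $E$ becomes large but stays bounded. Take $t=s_*/2$ in Section \ref{sec:qve}, and let $M$ be a large integer. By continuity there is $\eta>0$ such that $w_1=\omega(E+\i\eta)=\alpha+\i y$ satisfies $\eta y=tM$. We claim that
\begin{equation}\label{conv}
y^2|\zeta'(w_1)|\lesssim M+A .
\end{equation}
If $\eta\ge c_0y|\zeta'(w_1)|/2$, this follows from $\eta y=tM$. Otherwise Lemma \ref{lem:taylor}, applied at $w_1$, gives $E=\zeta(w_0)$ with $|w_0-w_1|\le c_0y$. Then $w_0=\omega(E)$, and $y^2|\zeta'(w_1)|\asymp(\Im w_0)^2|\zeta'(w_0)|\asymp K(E)$.

Border $H$ by $M$ rows and columns of independent Gaussian entries of variance $t$, giving the new diagonal entries mean $\alpha$. The new matrix $\hat H$ is of general Wigner-type, with model parameters independent of $M$. Its variance matrix is $(S^0\oplus0)+t\1\1^T$. So its density $\hat\varrho$ is the free convolution of $\varrho_0+M\delta_\alpha$ at time $t$, and the corresponding map is
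\[
\hat\zeta(w)=\zeta(w)+\frac{tM}{w-\alpha}.
\]
We have $\hat\zeta(w_1)=E$ and $\hat\zeta'(w_1)=\zeta'(w_1)+tM/y^2$. Hence $\pi\hat\varrho(E)=y/t$. Since $1+t\hat m'(E)=1/\hat\zeta'(w_1)$ and $|\hat\zeta'(w_1)|\le2$, the estimate \eqref{Ksize} gives $\hat K(E)\asymp y^2|\hat\zeta'(w_1)|$. By $\Re\zeta'(w_1)>0$ and \eqref{conv},
\[
cM\le\hat K(E)\le C(M+A).
\]
Fix $M$ large in terms of the model parameters. By the first assertion, the counting function of $\hat H$ at $E$ lies in a deterministic interval of length $2\log\hat K(E)$ with probability at least $\frac12$. By interlacing, it differs from $\N(E)$ by at most $M$. So $\N(E)$ has an atom of mass at least $c_A$. This keeps every affine image of $\N(E)$ at Kolmogorov distance at least $c_A/2$ from $Z$. The final assertion follows by passing to a subsequence along which $K(E)$ is bounded.
\end{proof}

\end{document}
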